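\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bfe}{\mathbf e}
\newcommand{\cT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{The Continuum Limit of Tensor Models\\ Beyond Perturbation Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the continuum limit of invariant tensor models of rank $D\ge3$ without expanding in $1/N$. The interactions may have any order and need not be melonic or stable. We control the exact sum over all Feynman graphs of volume $n$, uniformly for $n\le\varepsilon N^{D-1}$. This gives the $1/N$ expansion, with factorial bounds on the rest terms, all the way to the critical coupling. It also gives a double scaling limit at $n\sim N^{2D/3}$, in every rank. In this limit the random triangulation converges as a metric measure space to a Brownian graph, a continuum random tree with finitely many loops.

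For the quartic melonic model and $D\ge4$ we prove in addition that the critical point is reached by analytic continuation of the convergent integral, and that the partition function is there an Airy function.
\end{abstract}

\section{Introduction}

Tensor models generate random triangulations of any dimension $D$. For $D\ge3$ they have a $1/N$ expansion \cite{complete,uncoloring}, led by the melonic triangulations of the sphere. The melonic series converges up to a critical coupling, at which the typical volume diverges \cite{critical}, and large melonic triangulations converge to the continuum random tree \cite{melons}. This tuning is the continuum limit of the theory. It is performed after sending $N$ to infinity, and at a coupling for which the tensor integral diverges.

Gurau \cite{G} made the $1/N$ expansion of the quartic melonic model rigorous in a cardioid of small couplings. He asked what the tuning to criticality means outside perturbation theory, and whether the critical point can be reached by analytic continuation. He also proposed his expansion as a route to the double scaling limit. The constructive results were extended to all quartic interactions in \cite{DGRq}; the difficulty with higher orders is discussed in \cite{LR}.

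The double scaling limit was computed in \cite{DGR,GS,BGRT}, by keeping the most singular term at each order in $1/N$. The resulting series converges for $D<6$ and diverges for $D\ge6$. This procedure gives no bound on the discarded terms. Hence it does not say whether the model at finite $N$ has such a limit, nor which random space it would describe.

This paper treats these questions at finite $N$. The Feynman graphs of volume $n$ form a finite set. With positive couplings their amplitudes define a probability measure, which includes all topologies with their exact weights. We let $n$ and $N$ grow together and obtain the following, for any finite family of interactions satisfying two mild conditions.
\begin{itemize}
\item The perturbative series behaves like a convergent one, with the melonic radius of convergence, up to an order proportional to $N^{D-1}$.
\item The sum over graphs has a universal asymptotic form in the window $n\sim N^{2D/3}$, for $D<6$ as well as for $D\ge6$.
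\item In this window the geometry converges to a Brownian graph. This is the space found in \cite{ABG} for the components of the critical Erd\H os--R\'enyi graph.
\end{itemize}
For the model of \cite{G} in rank $D\ge4$, we also answer the question on analytic continuation affirmatively.

The main new step is a decomposition of each graph along the pairs of propagators which share all their faces. We prove that the pieces stay subcritical at the critical point, uniformly up to degrees of order $N^{D-1}$. They are glued together like the vertices of a vector model with $N^D$ components. Several ideas come from earlier work. The distinction between broken and unbroken chains is that of \cite{GS}. The graph $\Lambda$ below is the intermediate field graph of \cite{G,BLR}. The exploration which produces the Brownian excursion area follows \cite{Aldous,Spencer,ABG}. The Airy function is familiar from vector models \cite{NY}, and the collective mode of the quartic model was identified in \cite{DG}.

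The results have definite limits. For general interactions they concern the exact Feynman sums, since the integral need not exist. We do not prove the analytic continuation for $D=3$, and we do not describe the geometry for $n\gg N^{2D/3}$.

Section \ref{sec:pre} collects the definitions and the published results we use. Section \ref{sec:model} introduces the models and states the theorems. The proofs are in section \ref{sec:proofs}.

\section{Prerequisites}\label{sec:pre}

Throughout $D\ge3$. The letters $C$ and $\kappa$ denote positive constants which depend only on the model and may change from line to line.

\subsection{Bubbles and Feynman Graphs}

A {\bf bubble} $B$ is a connected bipartite graph with edges of colors $1,\dots,D$, having one edge of each color at every vertex. Its size $|B|$ is its number of white vertices. Placing a tensor $T\in(\mathbb C^N)^{\otimes D}$ on the white vertices and $\bar T$ on the black ones, and contracting the $c$-th indices along the edges of color $c$, defines the invariant $\Tr_B(T,\bar T)$. We write $M_c$ for the $N\times N$ matrix obtained by contracting $T$ with $\bar T$ on all indices but the $c$-th.

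A {\bf graph} $G$ is a disjoint union of bubbles, together with a perfect matching of the white and black vertices by edges of color $0$. It is dual to a triangulation with one $D$-simplex per vertex. Its {\bf faces} are the cycles of colors $(0,c)$, for $1\le c\le D$. If $G$ is connected and has $n=|G|$ white vertices, $b$ bubbles and $F$ faces, its {\bf degree} is
\begin{equation}\label{eq:deg}
\delta(G)=D-F+(D-1)(n-b).
\end{equation}
One has $0\le\delta(G)\le(D-1)n$ \cite{uncoloring}. A rooted graph has a distinguished white vertex. Connected rooted graphs have no automorphisms, and we count them up to isomorphism.

The {\bf flip} of two edges $(w,b)$ and $(w',b')$ of color $0$ replaces them by $(w,b')$ and $(w',b)$. For each $c$ it splits a face if the two edges lie on the same $(0,c)$-face, and merges two faces otherwise. We call the two edges {\bf twins} if they lie on the same face for every $c$. Two edges of color $0$ whose removal disconnects $G$ are twins, and flipping them gives two graphs whose degrees add up to $\delta(G)$.

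\subsection{Melonic Bubbles}

Pair the white and the black vertices of a bubble. The edges of color $c$ then define a permutation $\tau_c$ of the pairs. Write $|\tau|$ for the number of points minus the number of cycles of $\tau$. Joining each pair by an edge of color $0$ gives a graph of degree
\[
\epsilon_B=\sum_{c=1}^D|\tau_c|-(|B|-1).
\]
The bubble is {\bf melonic} if $\epsilon_B=0$ for some pairing. This pairing is then unique \cite{book}, and the incidence graph between the pairs and the cycles of all the $\tau_c$ is a tree. In particular, two pairs lie on a common cycle for at most one color. We always use this pairing for melonic bubbles, and an arbitrary one for the others.

\begin{proposition}\label{prop:nonmel}
A connected graph of degree $\delta$ contains at most $C\delta$ non melonic bubbles.
\end{proposition}

\begin{proof}
Let $\omega(B)$ be the sum of the genera of the jackets of $B$. By \cite{complete,uncoloring}, $\delta\ge\frac2{(D-1)!}\sum_B\omega(B)$. For $D\ge4$, the bubbles with $\omega(B)=0$ are melonic and we are done.

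For $D=3$ they are the planar bubbles, and we use a theorem of Bonzom \cite{Bonzom}. It states that if a connected graph maximizes $F$ among those with the same bubbles, then the vertices of each planar bubble can be paired so that the edges of color $0$ at each pair either coincide or form a $2$-edge cut. Flipping these cuts isolates the planar bubbles, and each non melonic one contributes at least $1$ to the degree. The bound holds for the maximizers, hence for all graphs.
\end{proof}

\subsection{Brownian Graphs}

Let $\bfe$ be the normalized Brownian excursion and let $\theta\ge0$. Bias the law of $\bfe$ by $\exp(\theta\int_0^1\bfe)$. Consider the real tree coded by $\bfe$, equipped with the image of the Lebesgue measure. Draw a Poisson process of intensity $\theta$ in $\{(t,u):0\le u\le\bfe(t)\}$. For each of its points $(t,u)$, identify the point $t$ of the tree with its ancestor at height $u$. The resulting compact metric measure space is the {\bf Brownian graph} $\mathcal M_\theta$ \cite{ABG}. The space $\mathcal M_0$ is the continuum random tree.

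We use the following theorem of Broutin and Marckert \cite{BM}. Take a uniform plane tree with $n$ nodes and prescribed offspring numbers. Suppose that the largest of these is $o(\sqrt n)$, and that their empirical law converges, with its second moment, to a law of mean $1$ and variance $\sigma^2>0$. Then the \L ukasiewicz path and the height process, divided by $\sqrt n$, converge jointly to $(\sigma\bfe,2\bfe/\sigma)$.

\section{Invariant Models at Criticality}\label{sec:model}

Fix a finite set $\mathfrak B$ of bubbles of size at least $2$, with weights $t_B>0$. The model has action
\[
N^{D-1}\Big(T\cdot\bar T-\sum_{B\in\mathfrak B}\frac{t_B\,z^{|B|}}{|\Aut B|}\Tr_B(T,\bar T)\Big).
\]
Its partition function is denoted $Z$. Its covariance has the Feynman expansion
\[
K=\frac{\langle T\cdot\bar T\rangle}N=1+N^{-D}z\partial_z\log Z=1+\sum_nW_n(N)z^n,\qquad W_n(N)=\sum_{|G|=n}t(G)N^{-\delta(G)}.
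\]
The last sum runs over the connected rooted graphs built from $\mathfrak B$, and $t(G)$ is the product of the weights of the bubbles of $G$. It makes sense for all real $N\ge1$. We assume:
\begin{itemize}
\item[(H1)] $\mathfrak B$ contains melonic bubbles, and they are not all of the form $\tr M_c^k$ with one and the same color $c$.
\item[(H2)] The greatest common divisor $d$ of the sizes of the melonic bubbles divides the sizes of the others.
\end{itemize}
The first condition excludes the models whose leading order is a rectangular matrix model. The second one only fixes the periodicity. The volume $n$ is always a multiple of $d$.

Let $V(y)=\sum t_By^{|B|}/|\Aut B|$, the sum being over the melonic bubbles. Define $y_*>0$ by $y_*^2V''(y_*)=1$, and set
\[
K_*=1+y_*V'(y_*),\qquad z_*=\frac{y_*}{K_*},\qquad\sigma^2=\frac{2+y_*^3V'''(y_*)}{K_*}.
\]
Thus $z_*$ is the critical point of the melonic series. Let $K_\delta(z)$ be the coefficient of $N^{-\delta}$ in $K$. Below, $\varepsilon>0$ is a constant which depends only on the model.

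\begin{theorem}[The $1/N$ expansion up to the critical point]\label{thm:exp}
For every $r<z_*$ there is $C_r$ such that, for all $|z|\le r$, $N\ge C_r$ and $s\ge0$,
\[
\Big|1+\sum_{n\le\varepsilon N^{D-1}}W_n(N)z^n-\sum_{\delta<s}\frac{K_\delta(z)}{N^\delta}\Big|\le C_r^{s+1}\,s!^{\frac1{D-1}}\,N^{-s}.
\]
\end{theorem}

Optimizing over $s$, the series in $z$ and the series in $1/N$ define the same function up to an error exponentially small in $N^{D-1}$. The bound also holds for complex weights of modulus at most $t_B$.

The order $N^{D-1}$ cannot be improved. Take $n/p$ copies of a bubble of size $p$, join them in a cycle, and match the remaining vertices arbitrarily. By \eqref{eq:deg} this gives
\begin{equation}\label{eq:lower}
W_n(N)\ge\big(\kappa\,n/N^{D-1}\big)^{n(1-1/p)}.
\end{equation}

The next two theorems concern the {\bf double scaling regime}
\begin{equation}\label{eq:regime}
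n,N\to\infty,\qquad n\le\varepsilon N^{D-1},\qquad\frac\sigma{K_*}\,\frac{n^{3/2}}{N^D}\to\theta\in[0,\infty).
\end{equation}
For $D\ge4$ the second condition follows from the other two. For $D=3$ it bounds $\theta$. Some such bound is necessary: by \eqref{eq:lower}, the next theorem is false for $D=3$ and $\theta$ large.

\begin{theorem}[Double Scaling]\label{thm:ds}
There is a sequence $z_N=z_*+O(1/N)$ such that, in the regime \eqref{eq:regime},
\[
W_n(N)\sim\frac{d\,K_*}{\sigma\sqrt{2\pi}}\;n^{-3/2}\,z_N^{-n}\;\EE\exp\Big(\theta\int_0^1\bfe\Big).
\]
\end{theorem}

Let $G_{n,N}$ be the random graph of size $n$ with law $t(G)N^{-\delta(G)}/W_n(N)$. We equip it with its graph distance and the uniform probability measure on its vertices.

\begin{theorem}[The Continuum Geometry]\label{thm:geom}
There is a constant $\gamma>0$, depending only on the melonic bubbles and their weights, such that in the regime \eqref{eq:regime}
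\[
\frac\sigma{2\gamma\sqrt n}\,G_{n,N}\longrightarrow\mathcal M_\theta
\]
in distribution, for the Gromov--Hausdorff--Prokhorov topology.
\end{theorem}

The model enters these limits only through a few constants. All the corrections in $1/N$, except the macroscopic loops, are absorbed in the shift from $z_*$ to $z_N$.

The model of \cite{G} has action $N^{D-1}(T\cdot\bar T+\lambda\sum_c\tr M_c^2)$. It corresponds to $t_B=1$ and $z^2=-2\lambda$, and its critical coupling is $\lambda_*=-1/(8D)$. The integral $Z(\lambda)$ converges for $\lambda>0$. We continue it clockwise to a neighborhood of the negative axis. Continuing counterclockwise gives the complex conjugate result.

\begin{theorem}[Analytic Continuation to the Critical Point]\label{thm:cont}
Let $D\ge4$. There are real numbers $\mu_N=1+O(N^{2-D})$ and constants $C_N\ne0$ such that, for $\lambda_*/\lambda=\mu_N+xN^{-2D/3}$,
\[
Z(\lambda)=C_N\,e^{-xN^{D/3}/2}\big(\Bi(x)+i\Ai(x)+o(1)\big),
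\]
locally uniformly in $x\in\mathbb C$. In particular, for real $x$ and large $N$ the continued covariance is finite, and
\[
K=2-2N^{-D/3}\,\frac{\Bi'(x)+i\Ai'(x)}{\Bi(x)+i\Ai(x)}+o(N^{-D/3}).
\]
\end{theorem}

At finite $N$ the melonic square root singularity is thus resolved into poles. They converge to the zeros of $\Bi+i\Ai$, which lie on the ray $\arg x=\pi/3$. The Airy function is the fixed coupling counterpart of the excursion area in theorem \ref{thm:ds}; see \cite{Janson}.

Two scales appear, the shift $N^{2-D}$ of the critical point and the width $N^{-2D/3}$ of the window. They cross at $D=6$. For $D<6$ the convergent series of \cite{DGR} lives at the larger scale and describes the shift. For $D\ge6$ the scale of \cite{DGR,GS} is that of the window.

\section{Proofs}\label{sec:proofs}

\subsection{Technical prerequisites}

\noindent{\bf Counting graphs of given degree.}

\begin{lemma}\label{lem:count}
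There are at most $C^nn^{\delta/(D-1)}$ connected rooted graphs of size $n$ and degree $\delta$.
\end{lemma}

\begin{proof}
For $S\subset\{1,\dots,D\}$ let $k(S)$ be the number of components of the subgraph with colors $\{0\}\cup S$. This function is supermodular, so its averages $k_j$ over $|S|=j$ form a convex sequence. As $k_1=F/D$ and $k_D=1$, we get $k_2\le k_1-\frac{k_1-1}{D-1}$. Hence there are colors $c\ne c'$ with
\[
\rho:=k(\{c\})+k(\{c'\})-k(\{c,c'\})\ge2k_1-k_2\ge\frac{F-1}{D-1}.
\]

Form an auxiliary graph whose nodes are the faces of colors $(0,c)$ and $(0,c')$. Each edge of color $0$ joins the two faces on which it lies. This graph has $k(\{c,c'\})$ components, so a spanning forest has $\rho$ edges. Root the forest and assign to each of its edges the face farther from the root. Starting from the leaves, each of these edges is the last unknown edge of its face. It is recovered from its white end by following the face for the right number of steps.

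Fix the bubbles, with labelled vertices. The matching of color $0$ is then determined by:
\begin{itemize}
\item the colors $c,c'$ and the white ends of the $\rho$ forest edges;
\item the colors and lengths of the assigned faces, which contain at most $2n$ edges of color $0$ in total;
\item the other edges of color $0$.
\end{itemize}
The first two items leave $C^n$ choices, and the third one $n!/\rho!$. Divide by the permutations of identical bubbles and use $k!\ge n^ke^{-n}$. The number of rooted graphs is then at most $C^nn^{n-b-\rho}$, and $n-b-\rho\le\delta/(D-1)$ by \eqref{eq:deg}.
\end{proof}

\noindent{\bf Graphs without twins.} A {\bf piece} is a connected graph without twins. For each color $c$, let $n_c(B)$ be the number of ordered couples of distinct pairs of $B$ lying on the same cycle of $\tau_c$, and set
\[
u_c(y)=\sum_{B\text{ melonic}}\frac{t_B\,n_c(B)}{|\Aut B|}\,y^{|B|}.
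\]
We have $n_c(B)\le|B|(|B|-1)$, with equality only for $\tr M_c^{|B|}$. So (H1) gives
\begin{equation}\label{eq:sub}
u_c(y_*)<y_*^2V''(y_*)=1.
\end{equation}
Fix $y_*<y_0<y_1$ with $u_c(y_1)<1$ for all $c$.

\begin{lemma}\label{lem:pieces}
The pieces of degree $0$ are the melonic bubbles closed along their pairing. For $\delta\ge1$, the rooted pieces of degree $\delta$ satisfy
\[
\sum_{\delta(P)=\delta}t(P)\,y_0^{|P|}\le(C\delta)^{\delta/(D-1)}.
\]
\end{lemma}

\begin{proof}
{\it Step 1: Few loops.} The edges of color $0$ of $P$ define a permutation $\tau_0$ of its $n$ pairs, with $v$ cycles say. Let $\Lambda$ be the bipartite multigraph whose nodes are the bubbles and the cycles of $\tau_0$, and whose edges are the pairs. Its number of loops is $L=n-b-v+1$.

Let $m_c$ be the number of orbits of the group generated by $\tau_0$ and $\tau_c$. Euler's relation gives $\cyc(\tau_0^{-1}\tau_c)\le|\tau_c|-v+2m_c$. Connectedness gives $\sum_c(v-m_c)\ge v-1$. Summing over $c$,
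\[
\delta\ge(D-2)L-\sum_B\epsilon_B.
\]
By proposition \ref{prop:nonmel}, $L\le C\delta$.

{\it Step 2: Chains.} If a pair is a bridge of $\Lambda$, the edges of color $0$ at its two vertices either coincide or disconnect $P$. As $P$ has no twins, every bridge is a fixed point of $\tau_0$. For $\delta=0$ this forces $P$ to be a single melonic bubble, closed along its pairing. Conversely such a graph has no twins, as two pairs share at most one cycle.

Let $\delta\ge1$ and delete the fixed points of $\tau_0$ from $\Lambda$. What remains is a single node, or has all valences at least $2$. The valences larger than $2$ add up to at most $6L$. Call a {\it link} a melonic bubble of valence $2$ whose two neighbors are cycles of length $2$. All but $C\delta$ of the bubbles are links, and the links form at most $C\delta$ chains.

A link has two pairs $p,p'$ which are not fixed by $\tau_0$. Say that it {\it transmits} the color $c$ if $p$ and $p'$ lie on the same cycle of $\tau_c$. A link transmits at most one color. If it does not transmit $c$, the $(0,c)$-face entering at $p$ leaves again at $p$, and likewise for $p'$. So if two adjacent links transmit no common color, the two edges between them are twins. Therefore, in a chain of at least two links, all the links transmit the same color.

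{\it Step 3: Shortening.} Remove a link of size $s$ from such a chain. This lowers $n-b$ by $s-1$. It removes the $(D-1)(s-2)$ faces internal to the link, and $D-1$ faces at the junction with its neighbor. The other faces keep their connections, so $\delta$ is unchanged.

Shortening every chain to one link yields a graph $P'$ of degree $\delta$ and size at most $C\delta$. Conversely, all the ways to lengthen one chain have total weight at most $(1-\max_cu_c(y_1))^{-1}$ at fugacity $y_1$. The choice of a root in $P$ is absorbed by $|P|y_0^{|P|}\le Cy_1^{|P|}$. The sum is thus at most $C^\delta$ times the number of rooted graphs $P'$, and lemma \ref{lem:count} concludes.
\end{proof}

From now on we keep only the pieces of degree at most $(D-1)\varepsilon N^{D-1}$. These include all the pieces of size at most $\varepsilon N^{D-1}$. Set
\[
\phi_N(y)=1+\sum_{P\text{ rooted}}t(P)N^{-\delta(P)}y^{|P|}.
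\]
We choose $\varepsilon$ so small that lemma \ref{lem:pieces} gives
\begin{equation}\label{eq:phi}
\phi_N(y)=1+yV'(y)+O(1/N),\qquad|y|\le y_0.
\end{equation}
For large $N$ the equation $y\phi_N'(y)=\phi_N(y)$ then has a root $y_N=y_*+O(1/N)$. We define $z_N=y_N/\phi_N(y_N)$.

\bigskip
\noindent{\bf Gluings.} A {\bf gluing} is a collection of pieces together with a permutation $\pi$ of their white vertices. Its {\it glued graph} is obtained by joining each white vertex $w$ to the former $0$-neighbor of $\pi(w)$.

Let $\Gamma$ be the bipartite multigraph whose nodes are the pieces and the cycles of $\pi$, and whose edges are the white vertices. We require $\Gamma$ to be connected and call $k$ its number of loops. The {\it weight} of the gluing is
\[
N^{-Dk}\prod_Pt(P)N^{-\delta(P)}.
\]
With $m$ pieces we have $k=|\pi|-m+1$. By \eqref{eq:deg}, this weight therefore equals $t(G)N^{-\delta(G)}$ when the glued graph $G$ is connected and has
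\begin{equation}\label{eq:generic}
F(G)=\sum_PF(P)-D|\pi|.
\end{equation}
Let $\widehat W_n$ be the total weight of the rooted gluings of size $n$.

A walk in $\Gamma$ is {\it monochromatic} if there is a color $c$ such that, in each piece it crosses, it enters and exits through white vertices of the same $(0,c)$-face. A gluing is {\bf good} if no closed non backtracking walk in $\Gamma$ is the concatenation of at most two monochromatic walks.

\begin{lemma}\label{lem:glue}
Let $n\le\varepsilon N^{D-1}$. Every connected graph of size $n$ is the glued graph of a gluing of the same weight; hence $W_n\le\widehat W_n$. The glued graph of a good gluing is connected, has the same weight, and determines it among the good gluings.
\end{lemma}

\begin{proof}
Starting from $G$, flip twins as long as possible. Each flip adds $D$ faces, so the process ends, after $j$ flips say, with a collection of pieces. Then $G$ is glued from them by a product $\pi$ of $j$ transpositions. As a transposition changes $F$ by at most $D$, we have $|\pi|=j$, and \eqref{eq:generic} holds.

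Now take a good gluing. Let $\Gamma_c$ be the incidence graph between the $(0,c)$-faces of the pieces and the cycles of $\pi$. Non backtracking walks in $\Gamma_c$ project to monochromatic non backtracking walks in $\Gamma$. So $\Gamma_c$ is a forest, and its components are the $(0,c)$-faces of $G$. This gives \eqref{eq:generic} and the connectedness of $G$.

Suppose that the edges of $G$ at $w$ and $w'$ are twins, and that $w$ and $w'$ lie in different cycles of $\pi$. For each $c$ these two cycles are joined by a path in $\Gamma_c$. If two of the $D$ projected walks differ, cancelling their common beginning and end leaves a forbidden closed walk. If all of them coincide, the first piece they cross contains twins. Both cases are impossible.

So the twins of $G$ are exactly the couples in a same cycle of $\pi$. Flipping them splits that cycle, which creates no forbidden walk. By induction, every maximal sequence of flips of twins ends with the original pieces. These and $G$ determine $\pi$.
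\end{proof}

\noindent{\bf Exploring a gluing.} We build a rooted gluing step by step, keeping a stack of {\it open} edges of color $0$. At the start we have the piece containing the root, with all its edges of color $0$ open. At each step we take the top open edge $(w,b_w)$ and reveal the final neighbor of $w$. If the stack has height $h$, there are three cases.
\begin{itemize}
\item[(a)] The neighbor is $b_w$. We close the edge.
\item[(b)] The neighbor is the black end of one of the other $h-1$ open edges. We flip the two edges and close the one at $w$. The other one keeps its place in the stack.
\item[(c)] The neighbor lies in a new piece $P$. We root $P$ at the edge of color $0$ ending there, and flip this edge with $(w,b_w)$. We close the edge at $w$ and push the $|P|$ edges starting at the white vertices of $P$.
\end{itemize}
Distinct open edges belong to distinct cycles of the current permutation. So $k$ is the number of steps (b).

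In case (c), call the white vertices of $P$ the children of $w$. Add a root node whose children are the white vertices of the first piece. This gives a plane tree with $n+1$ nodes, whose internal nodes carry rooted pieces. The heights $h_i$ of the stack form its \L ukasiewicz path, shifted by one. A rooted gluing is the same thing as such a tree together with a choice of (a) or (b) at each leaf.

Let $\cT$ be the Galton--Watson tree in which each node is a leaf with probability $1/\phi_N(y_N)$, and carries the rooted piece $P$ with probability $t(P)N^{-\delta(P)}y_N^{|P|}/\phi_N(y_N)$. It is critical. Write $\PP_n$ and $\EE_n$ for its law conditioned on having $n+1$ nodes. We have shown that
\begin{equation}\label{eq:exact}
\widehat W_n=\phi_N(y_N)\,z_N^{-n}\;\PP(|\cT|=n+1)\;\EE_n[\Pi],\qquad\Pi=\prod_{\text{leaves }i}\Big(1+\frac{h_i-1}{N^D}\Big).
\end{equation}

By \eqref{eq:phi} the offspring law has an exponential moment, uniformly in $N$. It converges to a law with span $d$, variance $\sigma^2$ and mass $1/K_*$ at zero. The cycle lemma and the local limit theorem give, as $n,N\to\infty$,
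\begin{equation}\label{eq:llt}
\PP(|\cT|=n+1)\sim\frac d{\sigma\sqrt{2\pi}}\,n^{-3/2}.
\end{equation}
So events whose probability decays faster than any power of $n$ remain negligible under $\PP_n$.

The path $h$ is a cyclic shift of a random walk bridge. By the local limit theorem, each half of this bridge has a bounded density with respect to the free walk. As $\max h\le n$, Doob's inequality gives $\PP_n(\max h\ge u)\le Ce^{-\kappa u^2/n}$ for all $u$. Since $\Pi\le\exp(nN^{-D}\max h)$, we obtain
\begin{equation}\label{eq:ui}
\EE_n[\Pi^2]\le C\exp\big(Cn^3N^{-2D}\big).
\end{equation}

\noindent{\bf Distances in the absence of loops.} Let $G_0$ be the graph obtained from $\cT$ by choosing (a) at every leaf. In $G_0$, the edge $(w,b_w)$ is replaced by a subgraph $G_w$, made of the pieces below $w$. This subgraph is attached to the rest only at $w$ and $b_w$.

\begin{lemma}\label{lem:dist}
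There is $\gamma>0$ such that, as $n,N\to\infty$, the following holds with $\PP_n$-probability tending to one. All pieces have size at most $\log^2n$, all faces of $G_0$ have length at most $C\log^4n$, and
\[
\max_{u,v}\big|d_{G_0}(u,v)-\gamma\,d_\cT(u,v)\big|=o(\sqrt n),
\]
the maximum being over the white vertices.
\end{lemma}

\begin{proof}
{\it Step 1: Faces.} The path of colors $(0,c)$ from $w$ to $b_w$ through $G_w$ is the {\it $c$-strand} of $w$. The nodes it visits form a Galton--Watson tree. Its offspring is the number of white vertices on the $(0,c)$-face through the root of the piece. By \eqref{eq:sub}, its mean $\beta_c$ satisfies
\[
\beta_c\longrightarrow\frac{y_*V'(y_*)+u_c(y_*)}{K_*}<1.
\]
So the lengths of strands, like the sizes of pieces, have uniform exponential tails. Each face of $G_0$ is a face of a piece whose edges of color $0$ are replaced by strands. The first two claims follow by a union bound. Below, $\tilde O(\cdot)$ hides powers of $\log n$.

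{\it Step 2: A law of large numbers.} Consider a line of descent $w_0,w_1,\dots$ under the size biased law. Block $i$ consists of the piece $P_i$ carried by $w_i$, the choice of $w_{i+1}$ in it, and the subtrees of its other white vertices. The blocks are independent and identically distributed.

For $i<j$, take $G_{w_i}$, replace $G_{w_j}$ by a single edge, and join $w_i$ to $b_{w_i}$ by an edge. Let $X_{ij}$ be the distance from $w_i$ to $w_j$ in this graph. It depends only on the blocks $i,\dots,j-1$.

A piece stays connected when two edges of color $0$ are removed. Therefore $X_{ij}\le\Theta_i+\dots+\Theta_{j-1}$, where $\Theta_i$ is $C|P_i|$ plus the total length of the $1$-strands of the white vertices of $P_i$ other than $w_{i+1}$. The $\Theta_i$ have uniform exponential moments.

In the graph which defines $X_{0,j+l}$, every path from $w_0$ to $w_{j+l}$ passes through $w_j$ or $b_{w_j}$. These two vertices are joined, both inside and outside $G_{w_j}$, by the $(0,1)$-face through the edge of color $0$ at $w_j$. So $|X_{0,j+l}-X_{0j}-X_{j,j+l}|$ is at most $C$ times the length of this face. The face passes through each further block, in either direction, with probability $\beta_1$, which stays away from $1$. Hence its mean length is bounded, and
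\[
|\EE X_{0,j+l}-\EE X_{0j}-\EE X_{0l}|\le C.
\]
It follows that $\EE X_{0j}/j$ is within $C/j$ of a limit $\gamma_N$. For fixed $j$, $\EE X_{0j}$ converges as $N\to\infty$. So $\gamma_N$ has a limit $\gamma$, which depends only on the pieces of degree $0$.

When $w_{i+1}$ is not the root of $P_i$, both $w_{i+1}$ and $b_{w_{i+1}}$ lie in $P_i$, and every path down the line must visit $P_i$. This has probability at least $1/2$, so $\gamma>0$.

{\it Step 3: Uniformity.} Let $J=\lfloor n^{1/8}\rfloor$. Cut a line of descent of length at most $\sqrt n\log n$ into stretches of $J$ generations. The variables $X/J$ attached to the stretches are independent and have uniform exponential moments. By Bernstein's inequality, for any $\eta>0$, the sum of the $X$ deviates from its mean by more than $\eta\sqrt n$ with probability at most $e^{-n^{1/4}}$ for large $n$.

Since $\cT$ is critical, the expected number of lines with given initial and final depths on which this happens is the same probability. So, with high probability under $\PP_n$, it happens on no line.

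On the event of step 1, each $X$ is within $\tilde O(1)$ of the corresponding distance in $G_0$. Distances along a line are additive up to $\tilde O(1)$ at each cut. The total error is $\tilde O(\sqrt n/J+J)$. The height of $\cT$ is of order $\sqrt n$ by \cite{BM}, so the claim holds when $u$ is an ancestor of $v$.

Otherwise let $u'$ and $v'$ be the children of the last common ancestor which lead to $u$ and to $v$. They lie in one piece, so $d_{G_0}(u',v')=\tilde O(1)$. A path from $u$ to $v$ passes within $\tilde O(1)$ of both of them. The claim follows.
\end{proof}

\subsection{Proofs of the Theorems}

\subsubsection{Proof of the $1/N$ expansion theorem \ref{thm:exp}}

For $n\le\varepsilon N^{D-1}$ we have $n^3N^{-2D}\le Cn/N^2$. Lemma \ref{lem:glue}, together with \eqref{eq:exact} and \eqref{eq:ui}, then gives for large $N$
\[
W_n(N)\le C\,(z_*^{-1}+C/N)^n.
\]
Fix $r<r'<z_*$ and set $N_n=\max\big(N_0,(n/\varepsilon)^{1/(D-1)}\big)$. For $N_0$ large, $W_n(N_n)\le Cr'^{-n}$ for all $n$.

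Let $N\ge N_0$. The difference to be bounded comes from two families of graphs. In the first one $n\le\varepsilon N^{D-1}$ and $\delta\ge s$, so that $N_n\le N$. In the second one $n>\varepsilon N^{D-1}$ and $\delta<s$, so that $N_n>N$. In both cases $N^{-\delta}\le(N_n/N)^sN_n^{-\delta}$. The difference is therefore at most
\[
CN^{-s}\sum_nN_n^s\,(r/r')^n\le C_r^{s+1}\,s!^{\frac1{D-1}}\,N^{-s}.
\]
\qed

\subsubsection{Proof of the double scaling theorem \ref{thm:ds} and of the geometry theorem \ref{thm:geom}}

\noindent{\it Step 1: The limit of the exploration.} Under $\PP_n$, given its offspring numbers, $\cT$ is uniform. By standard large deviation bounds these numbers satisfy the hypotheses of \cite{BM}, and the leaves have density $1/K_*$ in every macroscopic interval of time. So $h/(\sigma\sqrt n)$ and $\sigma/(2\sqrt n)$ times the height process converge to the same excursion $\bfe$, and
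\[
\log\Pi\longrightarrow\theta\int_0^1\bfe
\]
in distribution. By \eqref{eq:ui}, $\Pi$ is uniformly integrable. Hence \eqref{eq:exact} and \eqref{eq:llt} give the formula of theorem \ref{thm:ds} for $\widehat W_n$.

Now draw a gluing with probability proportional to its weight. Its tree has the law $\PP_n$ biased by $\Pi$. So lemma \ref{lem:dist} still holds, and the limiting excursion is biased by $\exp(\theta\int\bfe)$.

Given the tree, the leaves choose between (a) and (b) independently. Leaf $i$ flips with the edge in position $j<h_i$ of the stack with probability $(1+o(1))N^{-D}$. The points $(i/n,\,j/(\sigma\sqrt n))$ therefore converge to a Poisson process of intensity $\theta$ under the graph of $\bfe$.

The edge in position $j$ was pushed by an ancestor $a$ of $i$ with $h_a=j+\tilde O(1)$. The depth of $a$ is thus $2j/\sigma^2+o(\sqrt n)$. By the face and piece bounds of lemma \ref{lem:dist}, the black end of that edge is within $\tilde O(1)$ of $a$ in $G_0$.

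Each step (b) exchanges the black ends of two edges of $G_0$. So the glued graph $G$ is obtained from $G_0$ by $k$ flips, with $k$ tight. In the limit, the $2k$ flipped edges sit at the points which are identified in the definition of $\mathcal M_\theta$. These points are almost surely distinct. Hence, with high probability, the $2k$ edges are at mutual distances larger than $n^{1/3}$ in $G_0$.

\medskip
\noindent{\it Step 2: The gluing is good.} The graph $\Gamma$ is obtained from the tree $\Gamma_0$ associated to $G_0$ by identifying $k$ couples of nodes. These nodes are the cycles containing the flipped edges. A closed non backtracking walk in $\Gamma$ must contain a path of $\Gamma_0$ between two distinct such nodes.

If the walk is a concatenation of two monochromatic walks, this path is a concatenation of at most three. A monochromatic path of $\Gamma_0$ follows a single face of $G_0$. Faces and pieces have diameter $\tilde O(1)$, so two of the flipped edges would be at distance $\tilde O(1)$. This contradicts step 1.

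The gluing is therefore good with probability tending to one. By lemma \ref{lem:glue}, $W_n\sim\widehat W_n$, which proves theorem \ref{thm:ds}. Moreover, the total variation distance between the laws of $G$ and of $G_{n,N}$ tends to zero.

\medskip
\noindent{\it Step 3: The metric.} Each edge of $G_0$ removed by a flip lies on a face of length $\tilde O(1)$. This face contains no other removed edge, so it provides a detour in $G$. Up to $\tilde O(k)$, the distance in $G$ is therefore the distance in $G_0$ with $k$ shortcuts added.

By lemma \ref{lem:dist}, this is $\gamma$ times the distance in $\cT$ with the same shortcuts, up to $o(\sqrt n)$. The edges of color $1$ match the black vertices with the white ones, so the uniform measures agree in the limit.

The height process and the endpoints of the shortcuts converge jointly, by step 1. Coding a tree by a function, and gluing finitely many marked points, are continuous operations for the Gromov--Hausdorff--Prokhorov topology. This proves theorem \ref{thm:geom}. \qed

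\subsubsection{Proof of the analytic continuation theorem \ref{thm:cont}}

Put $\mu=\lambda_*/\lambda$. As $D\ge4$, it suffices to consider $|\mu-1|\le CN^{-2}$. We write $\langle\cdot\rangle$ for the normalized trace. A matrix of color $c$ acts on the $c$-th factor of $(\mathbb C^N)^{\otimes D}$.

\medskip
\noindent{\it Step 1: The continued integral.} Let $H_1,\dots,H_D$ be Hermitian matrices with density proportional to $\exp(-\frac12N^{D-1}\sum_c\tr H_c^2)$. For $\lambda>0$ the intermediate field representation reads
\[
Z=\EE\det\Big(1-i\sqrt{2\lambda}\sum_cH_c\Big)^{-1}.
\]
Rotating the $H_c$ by an angle smaller than $\pi/4$ continues $Z$ past $\arg\lambda=-\pi$. Near that ray we may let the matrices $i\sqrt{2\lambda}H_c$ run over $e^{i\pi/6}$ times the Hermitian matrices. We may also translate each of them by $1/(2D)$, since no pole is crossed.

Write them as $(1+y+X_c)/(2D)$, with $y$ a scalar and $\sum_c\tr X_c=0$. Set
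\[
X=\frac1D\sum_cX_c,\qquad q(X)=\frac1D\sum_c\langle X_c^2\rangle.
\]
Then $\langle X\rangle=0$, and $\langle X^2\rangle\le q(X)/D$ when the $X_c$ are Hermitian. Up to a factor independent of $\mu$,
\begin{equation}\label{eq:Z}
Z=\mu^{DN^2/2}e^{-N^D\mu/2}\int e^{-N^DS}\,dy\,dX,
\end{equation}
where, with $f(w)=w+\frac{w^2}2+\log(1-w)$,
\[
S=\tfrac12\big(q(X)-\langle X^2\rangle\big)+\langle f(y+X)\rangle+(\mu-1)\big(y+\tfrac12y^2+\tfrac12q(X)\big).
\]
The contour is $y=e^{i\pi/6}t$, $X_c=e^{i\pi/6}\xi_c$, with $t$ real and $\xi_c$ Hermitian.

\medskip
\noindent{\it Step 2: Localization.} For real $s$,
\[
\frac d{ds}\re f(e^{i\pi/6}s)=\frac{s^3}{2\,|1-e^{i\pi/6}s|^2},
\]
so $\re f(e^{i\pi/6}s)\ge\kappa\min(s^4,s^2)$. If $q(\xi)\le t^2/8$, at least half of the eigenvalues of $t+\xi$ have modulus at least $|t|/2$. Hence, at $\mu=1$,
\begin{equation}\label{eq:pos}
\re S\ge\kappa\big(q(\xi)+\min(t^4,t^2)\big).
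\end{equation}

Let $\varrho=\max(|t|,\|\xi_1\|,\dots,\|\xi_D\|)$ and fix a small $r>0$. For $\varrho\le2r$ we deform the contour as follows:
\begin{itemize}
\item the angle of $X$ goes from $\pi/6$ to $0$;
\item for $t<0$, the angle of $y/t$ goes from $\pi/6$ to $0$;
\item for $t>0$, the angle of $y/t$ goes from $\pi/6$ to $\pi/3$.
\end{itemize}
The rotation is complete for $\varrho\le r$, and is interpolated linearly in $\varrho$ between $r$ and $2r$. The Jacobian is bounded, since the differential is a unitary map times a rank one perturbation of the identity with bounded trace.

In this region $\langle f(y+X)\rangle=f(y)+O(r\,q(\xi))$. Also $f(y)=-y^3/3-y^4/4+O(y^5)$, so $\re f(y)\ge\kappa t^4$ at all the angles used. Thus \eqref{eq:pos} remains true on the new contour.

For $\varrho\ge r$ we have $|t|\ge r$ or $q(\xi)\ge r^2/(DN)$. Define
\[
\Xi_\mu(y)=\int_{\|X_c\|\le r}\exp\Big(-N^D\Big[\frac\mu2\,q(X)+\Big\langle\log\Big(1-\frac X{1-y}\Big)\Big\rangle\Big]\Big)dX,
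\]
where now the $X_c$ are Hermitian. Changing the variance of a Gaussian in $DN^2-1$ variables by a bounded factor costs $e^{CN^2}$. So the region $\varrho\ge r$ contributes at most
\[
\Xi_1(0)\exp\big(-\kappa N^{D-1}+CN^2+CN^{D-2}\big)
\]
to the integral in \eqref{eq:Z}. This is negligible for $D\ge4$. The rest of the integral is
\begin{equation}\label{eq:y}
\int\exp\Big(-N^D\big[f(y)+(\mu-1)(y+\tfrac12y^2)\big]\Big)\,\Xi_\mu(y)\,dy,
\end{equation}
along the segments from $-r$ to $0$ and from $0$ to $re^{i\pi/3}$.

\medskip
\noindent{\it Step 3: The massive modes.} Let $\nu$ be the probability measure defined by the integrand of $\Xi_1(0)$, and let $Y=N^Dq(X)$. For small $r$, the measure $\nu$ is uniformly log-concave for the Euclidean norm $Y^{1/2}$. It lives on a convex set and its density is maximal at $0$. The same is true after biasing by $e^{sY}$, for small $s\ge0$. Integration by parts bounds the mean of $Y$ under these measures by $CN^2$. Therefore $\nu(e^{sY})\le e^{CsN^2}$.

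The logarithmic Sobolev inequality for $\nu$ implies $\nu(e^{\Phi-\nu\Phi})\le\nu(e^{C|\nabla\Phi|^2})$ for real $\Phi$ \cite{BG}. Now
\[
\frac{\Xi_\mu(y)}{\Xi_1(0)}=\nu\Big(\exp\big[yQ-\tfrac12(\mu-1)Y+O(|y|^2Y)\big]\Big),\qquad Q=N^D\Big\langle\frac X{1-X}\Big\rangle.
\]
Since $\langle X\rangle=0$, we have $|Q|\le CY$ and $|\nabla Q|^2+|\nabla Y|^2\le CY$. Let $\ell=\nu(Q)$ and $m=\nu(Y)/2$; both are $O(N^2)$. The two inequalities above show that
\[
\frac{\Xi_\mu(y)}{\Xi_1(0)}\,e^{-\ell y+(\mu-1)m}
\]
is bounded by $C\exp(CN^2|y|^2)$, and that it tends to $1$ when $N|y|\to0$.

\medskip
\noindent{\it Step 4: The critical mode.} Set $\mu_N=1+\ell N^{-D}$, $\mu=\mu_N+xN^{-2D/3}$ and $y=N^{-D/3}\eta$. The term $\ell y$ cancels against the shift of $\mu$. As $2-2D/3<0$, we have $N^2|y|^2=o(1)|\eta|^2$. On the contour, $N^D\re f(y)\ge\kappa|\eta|^3$. By dominated convergence, \eqref{eq:y} equals $N^{-D/3}\,\Xi_1(0)\,e^{-(\mu-1)m}$ times
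\[
\int_{-\infty}^{\infty e^{i\pi/3}}e^{\eta^3/3-x\eta}\,d\eta+o(1)=\pi\big(\Bi(x)+i\Ai(x)\big)+o(1),
\]
locally uniformly in $x$. The factors $\mu^{DN^2/2}$ and $e^{-(\mu-1)m}$ depend on $x$ only through $e^{O(N^{2-2D/3})}$. Inserting this in \eqref{eq:Z} proves the formula for $Z$.

The functions $\Ai$ and $\Bi$ are real on the real axis and have no common zero. We may therefore take the logarithmic derivative there, using Cauchy's estimates. As $K=1-2\mu N^{-D/3}\partial_x\log Z$ and $\mu-1=o(N^{-D/3})$, the formula for $K$ follows. \qed

\end{document}
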